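\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\newtheorem{cmain}[main]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\DD}{\mathcal D}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\f}{\infty}

\begin{document}

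\title[Furstenberg's problem for two beta transformations]{Furstenberg's measure rigidity problem for two beta transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37E05, Secondary: 37A44, 11A63, 28A80}
\keywords{Beta transformation; measure rigidity; zero entropy; survivor set.}

\begin{abstract}
For $\beta>1$ let $T_\beta: x\mapsto\beta x\pmod 1$ act on $[0,1)$. Suppose that $\log\beta/\log\gamma$ is irrational and that $\beta,\gamma$ are not both integers. We prove that a non-atomic probability measure invariant under $T_\beta$ and $T_\gamma$ must be the Parry measure of both maps. No assumption is made on the entropy, or on the arithmetic nature of the bases. Thus the analogue of Furstenberg's $\times2\times3$ conjecture holds for every multiplicatively independent pair of bases apart from the pairs of integers, where it remains open. We also prove that every infinite set invariant under both maps is dense, so that only finitely many points survive a hole at $0$ under the joint action. If moreover $\mathbb Q(\beta)\ne\mathbb Q(\gamma)$, then every non-zero point has a dense orbit and $\delta_0$ is the only jointly invariant probability measure.
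\end{abstract}

\maketitle

\section{Introduction}\label{s1}

For a real number $\beta>1$ consider the $\beta$-transformation
\[
T_\beta:[0,1)\to[0,1);\quad x\mapsto\beta x-\lfloor\beta x\rfloor .
\]
By R\'enyi \cite{Renyi} and Parry \cite{Parry} it has a unique absolutely continuous invariant probability measure $\nu_\beta$, the \emph{Parry measure}. Its density is proportional to
\begin{equation}\label{eq:parry}
\sum_{n=0}^\f\beta^{-n}\mathbf 1_{[0,t_n)},\qquad\text{where } t_0=1,\quad t_{n+1}=\beta t_n-\lfloor\beta t_n\rfloor .
\end{equation}
The map has many other invariant sets and measures. The basic examples come from making a hole at $0$ and forming the survivor set
\[
K_\beta(t):=\set{x\in[0,1): T_\beta^n x\ge t\ \text{ for all } n\ge0}.
\]
Urba\'nski \cite{Urbanski} for $\beta=2$, and Kalle, Kong, Langeveld and Li \cite{KKLL} for $\beta\in(1,2]$, proved that $\dim_HK_\beta(t)$ decreases continuously from $1$ to $0$. For multinacci $\beta$, Baker and Kong \cite{BK} showed that the set and its dimension change at the same parameters $t$, and that these parameters form a set whose local dimension is $\dim_HK_\beta(t)$. Allaart and Kong \cite{AK} obtained a dimension identity of this kind for all $\beta>1$. So for one base the invariant sets are abundant, and they are well understood.

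This paper asks how much of this structure is shared with a second base. Write $\beta\nsim\ga$ if $\log\beta/\log\ga\notin\Q$. Call a set $X\subset[0,1)$ \emph{bi-invariant} if $T_\beta X\subset X$ and $T_\ga X\subset X$, and a Borel measure \emph{bi-invariant} if both maps preserve it. For integers $\beta\nsim\ga$, Furstenberg \cite{Furstenberg} proved that every infinite bi-invariant set is dense. The conjecture that bears his name states that Lebesgue measure is the only non-atomic bi-invariant probability measure. Rudolph \cite{Rudolph} and Johnson \cite{Johnson} proved this under a positive entropy hypothesis. For non-integer bases the strongest result we know of is due to Hochman and Shmerkin.

\begin{theorem}[\cite{HS}]\label{th:hs}
Let $\beta\nsim\ga$, with $\beta$ a Pisot number. If $\mu$ is a bi-invariant probability measure all of whose $T_\ga$-ergodic components have positive entropy, then $\mu=\nu_\beta=\nu_\ga$.
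\end{theorem}

Our main result removes both the Pisot hypothesis and the entropy hypothesis, as soon as one of the bases is not an integer.

\begin{main}\label{main:1}
Let $\beta,\ga>1$ with $\beta\nsim\ga$, and suppose that $\beta$ and $\ga$ are not both integers. If $\mu$ is a non-atomic bi-invariant probability measure, then
\[
\mu=\nu_\beta=\nu_\ga .
\]
\end{main}

The two Parry measures rarely agree. By (\ref{eq:parry}) they differ when exactly one base is an integer. Huang and Wang \cite{HW} showed that for non-integers $\beta<\ga$ they agree only when $\ga=\beta+1$ and $\beta^2=k\beta+l$ with integers $k\ge l\ge1$. For all other pairs in Theorem \ref{main:1}, every bi-invariant measure is therefore purely atomic.

The proof needs the topological counterpart, which holds without exceptions. Let $K_{\beta,\ga}(t)$ be the set of points whose orbit under the semigroup generated by $T_\beta$ and $T_\ga$ avoids the hole $[0,t)$.

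\begin{main}\label{main:2}
Let $\beta,\ga>1$ with $\beta\nsim\ga$. Then every infinite bi-invariant set is dense in $[0,1)$. In particular, $K_{\beta,\ga}(t)$ is finite for every $t>0$.
\end{main}

When the bases generate different fields even the finite orbits disappear.

\begin{cmain}\label{cor:3}
Let $\beta\nsim\ga$ and $\Q(\beta)\ne\Q(\ga)$. Then every $x\in(0,1)$ has a dense orbit under the semigroup generated by $T_\beta$ and $T_\ga$, and $\de_0$ is the only bi-invariant probability measure.
\end{cmain}

The positive entropy part of Theorem \ref{main:1}, and Theorem \ref{main:2}, follow a known pattern. As in the work of Shmerkin \cite{Shmerkin} and Wu \cite{Wu} on Furstenberg's intersection conjecture, invariance under two maps produces a large family of lines. We finish that argument with an incidence theorem of Orponen and Shmerkin \cite{OS}. The discontinuities cause no harm, because a point cut off by a discontinuity falls into the hole at $0$.

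The main new step is the case of zero entropy. It exploits the failure of $T_\beta$ and $T_\ga$ to commute, in loose analogy with the rigidity of non-commutative actions on tori \cite{BQ,BFLM}. Apply the two maps to one point in many different orders. Unless $\beta\ga$ is a Pisot number generating $\Q(\beta,\ga)$, a second absolute value on this field shows that exponentially many distinct points arise. (The use of conjugates to study $T_\beta$ is classical, see \cite{Schmidt}.) For transcendental bases these points may be super-exponentially close together, and we need a way to get positive entropy without any separation. For this we use the growth of entropy under convolution, in the spirit of Hochman \cite{Hochman}, together with decompositions into two-point measures as in Varj\'u \cite{Varju}. The analogous difficulty for self-similar measures is settled in the recent preprint \cite{OpenAI}, whose results we do not use. The remaining Pisot case is handled by comparing the jumps of the two maps.

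Section \ref{s2} collects basic facts on cylinders and local dimension. Section \ref{s3} treats positive dimension and proves Theorem \ref{main:2}. Theorem \ref{main:1} and Corollary \ref{cor:3} are proved in Section \ref{s4}, and Section \ref{s5} contains some remarks.

\section{Preliminaries and local dimension}\label{s2}

From now on $\beta,\ga>1$ are fixed with $\beta\nsim\ga$. Logarithms and entropies are taken in base $2$. For a word $w=\theta_1\ldots\theta_n$ over the alphabet $\set{\beta,\ga}$ put
\[
T_w:=T_{\theta_n}\circ\cdots\circ T_{\theta_1},\qquad S_w:=\theta_1\cdots\theta_n .
\]
We call $S_w$ the \emph{slope} of $w$. The \emph{digits} of $x$ along $w$ are the integers $\lfloor\theta_kT_{\theta_1\ldots\theta_{k-1}}x\rfloor$, $1\le k\le n$. The points with prescribed digits form an interval of the form $[a,b)$, called a \emph{cylinder} of $w$. We have
\begin{equation}\label{eq:affine}
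T_wx=S_wx-D_w(x),
\end{equation}
where $D_w$ is constant on cylinders and takes values in $\Z[\beta,\ga]$. Cylinders have length at most $1/S_w$, and their left endpoints are exactly the zeros of $T_w$. So $T_w$ is right-continuous, has finitely many zeros, and is continuous wherever it is non-zero. The cylinders of $T_\beta^n$ are called $\beta$-cylinders of order $n$.

Since $\beta\nsim\ga$, the group $G:=\set{\beta^a\ga^b: a,b\in\Z}$ is dense in $(0,\f)$. Moreover the slopes are non-lacunary (see \cite{Furstenberg}): for each $\eta>0$,
\begin{equation}\label{eq:nonlac}
\text{the interval $[y,(1+\eta)y)$ contains a slope $S_w$ for all sufficiently large $y$.}
\end{equation}

The following observation explains the role of the hole at $0$.

\begin{lemma}\label{lem:cut}
Suppose $x<x'$ lie in different cylinders of $w$. Then $T_wx'<S_w(x'-x)$. Furthermore, $1-T_ux\le S_u(x'-x)$ for some prefix $u$ of $w$.
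\end{lemma}
\begin{proof}
Let $u=v\theta$ be the shortest prefix along which the digits differ, and put $z=T_vx$, $z'=T_vx'$. Then $\theta z'-\theta z=S_u(x'-x)$ and $\theta z<\lfloor\theta z\rfloor+1\le\lfloor\theta z'\rfloor\le\theta z'$. Hence $T_ux'<S_u(x'-x)$ and $1-T_ux\le S_u(x'-x)$. The first claim follows because $T_{\theta'} y\le\theta' y$ for all $y$ and both letters $\theta'$.
\end{proof}

\begin{lemma}\label{lem:count}
An interval $[x,x+\beta^{-n})$ with $x\in[0,1)$ meets at most $n+1$ $\beta$-cylinders of order $n$.
\end{lemma}
\begin{proof}
Let $x'$ be a point of the interval whose digits first differ from those of $x$ at position $k\le n$. As $\beta^k(x'-x)<1$, its $k$-th digit exceeds that of $x$ by exactly one. By Lemma \ref{lem:cut} we have $T_\beta^ix'<\beta^{i-n}$ for $k\le i\le n$, so its digits at positions $k+1,\ldots,n$ vanish. Thus $k$ determines the cylinder of $x'$.
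\end{proof}

The \emph{local dimension} of a measure $\mu$ at $x$ is $\al_\mu(x):=\lim_{r\to0}\log\mu(B(x,r))/\log r$, when the limit exists. By the density theorem, restricting $\mu$ to a set $E$ does not change $\al_\mu$ at almost every point of $E$. The next lemma is standard. It applies equally to $T_\ga$.

\begin{lemma}\label{lem:dim}
Let $\mu$ be a $T_\beta$-invariant probability measure. Then $\al_\mu$ exists and lies in $[0,1]$ almost everywhere, $\al_\mu\circ T_\beta=\al_\mu$ almost everywhere, and
\[
\int\al_\mu\,d\mu=\frac{h(\mu,T_\beta)}{\log\beta}.
\]
If $\al_\mu=1$ almost everywhere, then $\mu=\nu_\beta$.
\end{lemma}
\begin{proof}
Let $Z_n(x)$ be the $\beta$-cylinder of order $n$ containing $x$. By the Shannon--McMillan--Breiman theorem, $-\frac1n\log\mu(Z_n(x))$ converges almost everywhere to an invariant function with integral $h(\mu,T_\beta)$.

We have $Z_n(x)\subset B(x,\beta^{-n})$. In the other direction, cut $[0,1)$ into intervals $J$ of length $\beta^{-n}$, and let $3J$ be the concentric interval of three times the length. By Lemma \ref{lem:count}, the points $x\in J$ with $\mu(Z_n(x))\le n^{-3}\mu(3J)$ have measure at most $(n+1)n^{-3}\mu(3J)$. Summing over $J$ and applying the Borel--Cantelli lemma, we get $\mu(B(x,\beta^{-n}))\le n^3\mu(Z_n(x))$ for almost every $x$ and all large $n$. So $\al_\mu\log\beta$ is the above invariant function.

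The bound $\al_\mu\le1$ holds almost everywhere for any measure on $\R$. The last claim holds because $\nu_\beta$ is the only invariant probability measure with entropy $\log\beta$, see \cite{Hofbauer}.
\end{proof}

\section{Positive dimension and the proof of Theorem \ref{main:2}}\label{s3}

Both results of this section come from the following statement.

\begin{proposition}\label{prop:lines}
For every $\al\in(0,1)$ there is $\ep>0$ such that no probability measure $\nu$ on $[0,1)$ has both of the following properties.
\begin{enumerate}[{\rm(i)}]
\item $\al_\nu(x)\ge\al-\ep$ for $\nu$-almost every $x$.
\item For every $\eta>0$ there is $\rho\in2^{-\mathbb N}$ such that, for all small $\de\in2^{-\mathbb N}$, some union $A\subset[\rho,1)$ of at most $\de^{-\al-\ep}$ dyadic intervals of length $\de$ satisfies $\nu(T_w^{-1}A)\ge1-\eta$ for all words $w$.
\end{enumerate}
\end{proposition}

We first recall the incidence theorem. A non-empty finite family $\mathcal P$ of dyadic squares of side $\de$ is a \emph{$(\de,s,C)$-set} if every dyadic square of side $r\in[\de,1]$ contains at most $Cr^s\#\mathcal P$ of its members. A dyadic $\de$-square $Q\subset[-1,1)\times\R$ is identified with the \emph{$\de$-tube} formed by the lines $y=ax+b$ with $(a,b)\in Q$. The following is the case $t=1$ of \cite[Theorem 1.3]{OS}.

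\begin{theorem}[\cite{OS}]\label{th:os}
For every $\al\in(0,1)$ there is $\ep_0>0$ such that the following holds for all small $\de\in2^{-\mathbb N}$. Let $\mathcal P$ be a $(\de,1,\de^{-\ep_0})$-set of squares in $[0,1)^2$. For each $p\in\mathcal P$ let $\mathcal T(p)$ be a $(\de,\al,\de^{-\ep_0})$-set of $\de$-tubes meeting $p$. Then $\#\bigcup_p\mathcal T(p)\ge\de^{-2\al-\ep_0}$.
\end{theorem}

We also need a version of Pliss's lemma. Let $I_n(x)$ be the dyadic interval of length $2^{-n}$ containing $x$.

\begin{lemma}\label{lem:pliss}
Let $0<2\ep<\al$, and let $\nu$ satisfy {\rm(i)} above. There is $c>0$ such that for every $m\ge1$ the set
\[
G_n:=\set{x:\ \nu(I_{n+i}(x))\le2^{-(\al-2\ep)i}\,\nu(I_n(x))\ \text{ for }0\le i\le m}
\]
satisfies $\nu(G_n)\ge c$ for infinitely many $n$.
\end{lemma}
\begin{proof}
Put $L_k(x)=\log\nu(I_k(x))-\log\nu(I_{k+1}(x))\ge0$. Then $\nu(L_k>y)\le2^{1-y}$. So we can choose $C\ge1$ with $\int(L_k-C)^+d\nu\le\ep/2$ for all $k$. By (i) and Fatou's lemma,
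\[
\liminf_{N\to\f}\frac1N\sum_{k<N}\int\min\set{L_k,C}\,d\nu\ge\al-\frac{3\ep}2 .
\]
Fix $x$ and move through the integers from $k=0$ as follows. If $x\in G_k$, go to $k+1$. Otherwise there is $1\le i\le m$ with $L_k(x)+\dots+L_{k+i-1}(x)<(\al-2\ep)i$, and we go to $k+i$. This gives
\[
\sum_{k<N}\min\set{L_k(x),C}\le(\al-2\ep)(N+m)+C\,\#\set{k<N: x\in G_k}.
\]
Integrating, we see that $c=\ep/(3C)$ works.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lines}]
Take $\ep_0$ from Theorem \ref{th:os} and $\ep=\frac13\min\set{\ep_0,\al}$. Suppose $\nu$ satisfies (i) and (ii). Take $c$ from Lemma \ref{lem:pliss}, and apply (ii) with $\eta=c/4$ and a small $\de=2^{-m}$. Implied constants below do not depend on $\de$.

Choose $n$ with $\nu(G_n)\ge c$, so large that by (\ref{eq:nonlac}) each of the $M=\rho/(2\de)$ dyadic $\de$-intervals in $[\rho/2,\rho)$ contains a number $s_i=2^{-n}S_{w_i}$, $1\le i\le M$. Put $G'=G_n\cap T_{w_1}^{-1}A$. Then $\nu(G'\cap T_{w_i}^{-1}A)\ge c/2$ for every $i$. Hence there is a dyadic interval $I=[x_0,x_0+2^{-n})$ of positive measure such that the sets $E_i=I\cap G'\cap T_{w_i}^{-1}A$ satisfy $\frac1M\sum_i\nu(E_i)\ge\frac c2\nu(I)$. At least $cM/4$ indices then have $\nu(E_i)\ge\frac c4\nu(I)$. Call these indices good.

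Write $b(x)=2^n(x-x_0)\in[0,1)$ and $y_i=T_{w_i}x_0$. If $x\in E_i$, then $T_{w_i}x\ge\rho>s_ib(x)$. By Lemma \ref{lem:cut} the points $x_0$ and $x$ lie in the same cylinder of $w_i$, and so
\begin{equation}\label{eq:line}
y_i+s_ib(x)=T_{w_i}x\in A\qquad\text{for all }x\in E_i.
\end{equation}
Thus the point $(s_i,y_i)$ lies on the line with slope $-b(x)$ and intercept $T_{w_i}x$. Let $\mathcal P$ consist of the dyadic $\de$-squares containing the points $(s_i,y_i)$ with $i$ good. There are $\gtrsim\de^{-1}$ of them and they lie in distinct columns, so $\mathcal P$ is a $(\de,1,O(1))$-set.

For good $i$, push the normalised restriction of $\nu$ to $E_i$ forward by $x\mapsto(-b(x),T_{w_i}x)$. Since $E_i\subset G_n$, the image gives mass $O(r^{\al-2\ep})$ to each dyadic square of side $r\in[\de,1]$. It is carried by $O(\de^{-1})$ squares of side $\de$. By pigeonholing, some family $\mathcal T_i$ of these squares has total mass $\gtrsim1/m$, while the masses of its members are within a factor $2$ of each other. Then $\mathcal T_i$ is a $(\de,\al-2\ep,O(m))$-set, and hence a $(\de,\al,\de^{-\ep_0})$-set. By (\ref{eq:line}) each of its tubes contains $(s_i,y_i)$.

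Finally, $I\cap G'=E_1$. So (\ref{eq:line}) with $i=1$ shows that $b(I\cap G')$ meets $O(\de^{-\al-\ep})$ dyadic $\de$-intervals. All the intercepts lie in $A$. Therefore $\#\bigcup_i\mathcal T_i=O(\de^{-2\al-2\ep})$, which contradicts Theorem \ref{th:os} when $\de$ is small.
\end{proof}

\begin{lemma}\label{lem:01}
If $\mu$ is a bi-invariant probability measure, then $\al_\mu\in\set{0,1}$ almost everywhere.
\end{lemma}
\begin{proof}
Otherwise the support of the distribution of $\al_\mu$ contains some $\al\in(0,1)$. Take $\ep<\al$ as in Proposition \ref{prop:lines}, and let $\nu$ be the normalised restriction of $\mu$ to $\set{|\al_\mu-\al|<\ep/2}$. By Lemma \ref{lem:dim}, applied to both maps, $\nu$ is bi-invariant. It is non-atomic and satisfies (i).

Given $\eta$, choose $\rho$ with $\nu([0,\rho))<\eta/2$. For small $\de$ the points with $\nu(B(x,\de))\ge\de^{\al+2\ep/3}$ have measure at least $1-\eta/2$, and they meet at most $\de^{-\al-\ep}$ dyadic $\de$-intervals. Let $A$ be the union of those intervals that lie in $[\rho,1)$. Then $\nu(T_w^{-1}A)=\nu(A)\ge1-\eta$ for all $w$. So (ii) holds, a contradiction.
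\end{proof}

\begin{proof}[Proof of Theorem \ref{main:2}]
Let $X$ be infinite and bi-invariant. If $S_wx<1$ then $T_wx=S_wx$. So if $X$ contains arbitrarily small positive numbers, it is dense by (\ref{eq:nonlac}). We therefore assume that $X\cap(0,t)=\emptyset$ for some $t>0$, and derive a contradiction.

First we show that the closure of $X-X$ contains an interval. There are two cases.

Case (I). $X\cap(1-\rho,1)=\emptyset$ for some $\rho>0$. If $x<x'$ are in $X$ and $S_w(x'-x)<\rho$, then by the second part of Lemma \ref{lem:cut} they lie in the same cylinder of $w$. So $S_w(x'-x)\in X-X$. As $x'-x$ can be arbitrarily small, (\ref{eq:nonlac}) shows that $X-X$ is dense in $(0,\rho)$.

Case (II). $\sup X=1$. Let $x\in X$ and $S_w(1-x)<t$. By Lemma \ref{lem:cut}, any $x'\in X\cap(x,1)$ outside the cylinder of $x$ has $T_wx'<t$, and hence $T_wx'=0$. There are only finitely many such $x'$, so $[x,1)$ lies in a single cylinder of $w$. Thus $S_w(1-x)$ is in the closure of $X-X$. Letting $x\to1$ and using (\ref{eq:nonlac}), we find that $X-X$ is dense in $(0,t)$.

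It follows that the upper box dimension of $X$ is at least $1/2$. Let $\Sigma$ be the closure of the set of digit sequences of points of $X$ under $T_\beta$. It is a subshift; write its topological entropy as $\al\log\beta$. Covering $X$ by cylinders shows that its upper box dimension is at most $\al$. Hence $\al\ge1/2$.

Take an ergodic measure of maximal entropy on $\Sigma$. It is non-atomic, and only countably many elements of $\Sigma$ fail to be the digit sequence of a point of $[0,1)$. So it defines an ergodic $T_\beta$-invariant measure $\nu$ on $\overline X$, and $\al_\nu=\al$ almost everywhere by Lemma \ref{lem:dim}. Since $\nu((0,t))=0$, we have $\nu\ne\nu_\beta$, and so $\al<1$.

Almost every $x$ avoids the countably many zeros of the maps $T_w$. At such a point every $T_w$ is continuous, so $T_wx\in\overline X\cap[t,1)$. Choose a dyadic $\rho\le t$, and let $A$ be the union of the dyadic $\de$-intervals meeting $\overline X\cap[\rho,1)$. Then $\nu$ satisfies (i) and (ii) of Proposition \ref{prop:lines} for every $\ep>0$, which is impossible.

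The last assertion holds because $K_{\beta,\ga}(t)$ is bi-invariant and not dense.
\end{proof}

\begin{corollary}\label{cor:support}
A non-atomic bi-invariant probability measure $\mu$ has full support.
\end{corollary}
\begin{proof}
The set of $x$ with $T_wx\in\operatorname{supp}\mu$ for all $w$ is bi-invariant and has full measure. So it is infinite, and Theorem \ref{main:2} applies.
\end{proof}

\section{Zero entropy and the proof of Theorem \ref{main:1}}\label{s4}

In view of Lemma \ref{lem:01}, what remains is the following.

\begin{proposition}\label{prop:zero}
Suppose that $\beta$ and $\ga$ are not both integers. Then there is no non-atomic bi-invariant probability measure $\mu$ with $\al_\mu=0$ almost everywhere.
\end{proposition}

We argue by contradiction. Until the proposition is proved, $\mu$ denotes such a measure. It has full support by Corollary \ref{cor:support}, and zero entropy for both maps by Lemma \ref{lem:dim}.

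The first goal is Lemma \ref{lem:sublinear}, which says that changing the order of the two maps produces little entropy. To prove it we measure how much of a measure can be arranged in pairs at a given distance.

\begin{definition}
Let $\nu$ be a finite measure on $\R$ and let $j\ge0$. A \emph{$j$-pairing} of $\nu$ is a measure $\la$ on
\[
\set{(x,x')\in\R^2:\ 2^{-j-1}\le x'-x<2^{-j}}
\]
whose two marginals have sum at most $\nu$. Let $p_j(\nu)$ be the supremum of the total masses $|\la|$ of all $j$-pairings of $\nu$.
\end{definition}

The functional $p_j$ is translation invariant, homogeneous and superadditive. For $j\ge-1$ let $\DD^u_j$ be the partition of $\R$ into the intervals $u+2^{-j}[k,k+1)$, $k\in\Z$. We write $\mathbb E$ for the average over $u\in[0,2)$, and $H(\nu)$ for the Shannon entropy of a finitely supported probability measure.

\begin{lemma}\label{lem:pairing}
Let $\nu$ be a probability measure on $\R$ with bounded support.
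\begin{enumerate}[{\rm(i)}]
\item For every $J\ge0$ we have $\sum_{j=0}^Jp_j(\nu)\le2\,\mathbb E\,H(\nu,\DD^u_{J+1})$.
\item If the support of $\nu$ is finite and has diameter less than $1$, then
\[
H(\nu)\le1+10\sum_{j\ge0}\sqrt{p_j(\nu)}.
\]
\item If $k\ge2$ and the $k$-fold convolution $\nu^{*k}$ is carried by $N$ points, then
\[
\#\set{j: p_j(\nu)\ge1/k}\le5\log N.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\la$ be a $j$-pairing, so that $\nu\ge\int(\de_x+\de_{x'})\,d\la$. The two points of a pair lie in different atoms of $\DD^u_{j+1}$. For at least half of the $u$ they lie in the same atom of $\DD^u_{j-1}$. Conditional entropy is concave in the measure, so $\mathbb E\,H(\nu,\DD^u_{j+1}\mid\DD^u_{j-1})\ge|\la|$. Now sum over $j$.

(ii) Let $m_j(u)$ be the sum, over the atoms of $\DD_j^u$, of the mass of the lighter half of the atom. The entropy of a probability vector $(a,1-a)$ is at most $2\sqrt{\min\set{a,1-a}}$. So the Cauchy--Schwarz inequality gives
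\begin{equation}\label{eq:mj}
H(\nu,\DD^u_{j+1}\mid\DD^u_j)\le2\sqrt{m_j(u)}.
\end{equation}
For $y\in\R$ let $\nu_y^-$ and $\nu_y^+$ be the restrictions of $\nu$ to $[y-2^{-j-1},y)$ and $[y,y+2^{-j-1})$. Let $\la_y$ be the multiple of $\nu_y^-\times\nu_y^+$ with mass $\min\set{|\nu_y^-|,|\nu_y^+|}$. Then $\mathbb E\,m_j=2^j\int_\R|\la_y|\,dy$.

Write $\la_y=\sum_{i\ge j}\la_{y,i}$, where $\la_{y,i}$ is the part on which $2^{-i-1}\le x'-x<2^{-i}$. The marginals of $\la_{y,i}$ have sum at most the restriction of $\nu$ to $(y-2^{-i},y+2^{-i})$. As $y$ runs over a coset of $2^{1-i}\Z$ these intervals are disjoint, so the corresponding $\la_{y,i}$ add up to an $i$-pairing of $\nu$. Hence $\int|\la_{y,i}|\,dy\le2^{1-i}p_i(\nu)$, and
\[
\mathbb E\,m_j\le\sum_{i\ge j}2^{j+1-i}p_i(\nu).
\]
Since $H(\nu,\DD_0^u)\le1$, summing (\ref{eq:mj}) over $j$ and averaging over $u$ gives
\[
H(\nu)\le1+2\sum_{j\ge0}\sum_{i\ge j}2^{(j+1-i)/2}\sqrt{p_i(\nu)}\le1+10\sum_{i\ge0}\sqrt{p_i(\nu)}.
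\]

(iii) Let $\la,\la'$ be $j$-pairings of probability measures $\nu,\nu'$. Let $\tau$ be $\nu$ minus the two marginals of $\la$. Translate the pairs of $\la$ by a $\nu'$-distributed amount, and the pairs of $\la'$ by a $\tau$-distributed amount. Together these form a $j$-pairing of $\nu*\nu'$ of mass $|\la|+(1-2|\la|)|\la'|$. Therefore
\[
1-2p_j(\nu*\nu')\le(1-2p_j(\nu))(1-2p_j(\nu')).
\]
If $p_j(\nu)\ge1/k$, it follows that $p_j(\nu^{*k})\ge(1-e^{-2})/2>2/5$. On the other hand $\sum_jp_j(\nu^{*k})\le2\log N$ by (i).
\end{proof}

\begin{lemma}\label{lem:decay}
We have $p_j(\mu)\to0$ as $j\to\f$.
\end{lemma}
\begin{proof}
Suppose that $p_i(\mu)>2c>0$ for infinitely many $i$. Choose $\rho\in(0,1)$ with $\mu([0,\rho))<c$. Take such an $i$, an $i$-pairing of mass greater than $2c$, and an integer $k\ge0$ with $\beta^k2^{-i}\le\rho$. Push the pairing forward by $T_\beta^k\times T_\beta^k$. The two marginals still have sum at most $\mu$.

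Discard the pairs with $T_\beta^kx'<\rho$, which have mass less than $c$. By Lemma \ref{lem:cut}, every remaining pair has had its difference multiplied by exactly $\beta^k$. The new differences fall into at most two dyadic ranges. So $p_j(\mu)\ge c/2$ for some $j\in[0,i]$ with $|j-(i-k\log\beta)|\le1$. Letting $k$ vary, we get
\[
\limsup_{i\to\f}\frac1i\sum_{j\le i}p_j(\mu)>0.
\]
But $\al_\mu=0$ almost everywhere, so all but $o(1)$ of the mass of $\mu$ is covered by $2^{o(i)}$ intervals of length $2^{-i}$. Hence $H(\mu,\DD^u_{i+1})=o(i)$ uniformly in $u$. This contradicts Lemma \ref{lem:pairing}(i).
\end{proof}

\begin{lemma}\label{lem:sublinear}
Let $u_0,u_1$ be two words with the same slope $\La$. Let $x$ have law $\mu$, and let $W$ be a concatenation of $n$ words chosen uniformly from $\set{u_0,u_1}$, independently of each other and of $x$. Then the conditional entropy of $T_Wx$ given $x$ satisfies
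\[
H(T_Wx\mid x)=o(n)\quad\text{as }n\to\f.
\]
\end{lemma}
\begin{proof}
Let $E$ be the finite set of values of $D_{u_0}$ and $D_{u_1}$. By (\ref{eq:affine}),
\begin{equation}\label{eq:box}
T_Wx-\La^nx=-\sum_{l=1}^ne_l\La^{n-l}\quad\text{with }e_l\in E.
\end{equation}
Let $\nu$ be the law of this random variable, and $\nu_x$ its conditional law given $x$. The map $x\mapsto\nu_x$ takes finitely many values, and each $\nu_x$ has finite support of diameter less than $1$. Since $T_Wx$ has law $\mu$, we have
\[
\nu=\int\nu_x\,d\mu(x)\qquad\text{and}\qquad\mu=\int\de_{\La^nx}*\nu_x\,d\mu(x).
\]
Combining pairings of the measures $\nu_x$, we obtain
\begin{equation}\label{eq:qj}
q_j:=\int p_j(\nu_x)\,d\mu(x)\le\min\set{p_j(\nu),\,p_j(\mu)}.
\end{equation}

A sum of $k$ numbers of the form (\ref{eq:box}) is determined by how often each $e\in E$ occurs at each position $l$. So $\nu^{*k}$ is carried by at most $(k+1)^{n\#E}$ points. Taking $k=2^i$ in Lemma \ref{lem:pairing}(iii) and using (\ref{eq:qj}), we get
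\[
\#\set{j: q_j\ge2^{-i}}\le5(i+1)\,n\,\#E\qquad\text{for all }i\ge1.
\]
Fix $i_0\ge1$. By Lemma \ref{lem:decay} and (\ref{eq:qj}) there is $J$, independent of $n$, with $q_j<2^{-i_0}$ for all $j\ge J$. Lemma \ref{lem:pairing}(ii) and Jensen's inequality now give
\[
H(T_Wx\mid x)=\int H(\nu_x)\,d\mu\le1+10\sum_j\sqrt{q_j}\le1+10J+50\,n\,\#E\sum_{i>i_0}(i+1)2^{-(i-1)/2}.
\]
Divide by $n$, let $n\to\f$, and then let $i_0\to\f$.
\end{proof}

We now bring in the arithmetic of the field $\KK:=\Q(\beta,\ga)$. Consider the embeddings $\si$ of $\KK$ into $\C$, other than the inclusion, and the embeddings into complete non-archimedean valued fields. Call such an embedding \emph{expanding} if $\max\set{|\si\beta|,|\si\ga|}>1$.

\begin{lemma}\label{lem:expanding}
There is no expanding embedding of $\KK$.
\end{lemma}
\begin{proof}
Suppose $\si$ is expanding. By symmetry we may assume $|\si\beta|>1$. Write $\beta'=\si\beta$ and $\ga'=\si\ga$. We read the $\beta$-expansion of $x$ in the new base, setting
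\[
V(x):=\sum_{i=1}^\f\frac{\lfloor\beta T_\beta^{i-1}x\rfloor}{(\beta')^{i}}.
\]
The function $V$ is bounded and right-continuous on $[0,1)$. For a word $w$ put
\[
\Delta_w(x):=V(T_wx)-\si(S_w)V(x)+\si(D_w(x)).
\]
Then $\Delta_\beta\equiv0$, and $\Delta:=\Delta_\ga$ is bounded and right-continuous. By (\ref{eq:affine}),
\begin{equation}\label{eq:cocycle}
\Delta_{wu}(x)=\si(S_u)\Delta_w(x)+\Delta_u(T_wx)\quad\text{for all words }w,u.
\end{equation}

First we show that $\Delta\not\equiv0$. Otherwise $V(\theta x)=\si(\theta)V(x)$ whenever $\theta\in\set{\beta,\ga}$ and $\theta x<1$. Also $V(1/\beta)=1/\beta'$. Any $g\in G\cap(0,1)$, and also $1/\beta$, is obtained from $(\beta\ga)^{-N}$, for $N$ large, by multiplications by $\beta$ and $\ga$. Hence
\[
V(g)=\si(g)\quad\text{for all }g\in G\cap(0,1).
\]
Right-continuity of $V$ at $1/\beta$ shows that the homomorphism $\si|_G$ is continuous. So it extends to a continuous multiplicative homomorphism $\chi$ on $(0,\f)$, and $V=\chi$ on $(0,1)$.

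In the non-archimedean case $|\chi|$ is locally constant, hence equal to $1$, which contradicts $|\beta'|>1$. In the complex case $\chi(y)=y^s$ for some $s\in\C\setminus\set0$. For small $y>0$ the definition of $V$ gives $V((1+y)/\beta)=(1+V(y))/\beta'$, that is, $(1+y)^s=1+y^s$. Differentiating, we find $s=1$. Then $\si$ fixes $\beta$ and $\ga$, so it is the inclusion. This is a contradiction.

So there are $c>0$ and a non-degenerate interval $U$ on which $|\Delta|\ge c$. Put $M=\sup|\Delta|$. Choose $m$ with
\[
|\beta'|^m|\ga'|\ge2\qquad\text{and}\qquad c|\beta'|^m>M+4M/|\ga'|.
\]
Let $u_0$ be the word consisting of $\ga$ followed by $m$ letters $\beta$, and let $u_1$ consist of $m$ letters $\beta$ followed by $\ga$. Both have slope $\La=\beta^m\ga$. By (\ref{eq:cocycle}), $\Delta_{u_0}=(\beta')^m\Delta$ and $\Delta_{u_1}=\Delta\circ T_\beta^m$. For any concatenation $w=u_{i_1}\ldots u_{i_l}$, repeated use of (\ref{eq:cocycle}) gives
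\[
\big|\si(\La)^{1-l}\Delta_w(x)-\Delta_{u_{i_1}}(x)\big|\le M|\beta'|^m\sum_{k\ge1}|\si\La|^{-k}\le\frac{2M}{|\ga'|}.
\]
If $x\in U$, then $|\Delta_{u_0}(x)|\ge c|\beta'|^m$, while $|\Delta_{u_1}(x)|\le M$. So $x$, $l$ and $\Delta_w(x)$ determine $i_1$. In turn, $\Delta_w(x)$ is determined by $x$, $l$ and $T_wx$, because $D_w(x)=\La^lx-T_wx$.

Now let $x$ and $W=u_{i_1}\ldots u_{i_n}$ be as in Lemma \ref{lem:sublinear}. The point $x_k$ reached after the first $k-1$ blocks has law $\mu$, and it is a function of $x,i_1,\ldots,i_{k-1}$. When $x_k\in U$, we have just shown that $x_k$ and $T_Wx$ determine the fair bit $i_k$. By the chain rule for mutual information,
\[
H(T_Wx\mid x)\ge\sum_{k=1}^nI(i_k;\,T_Wx\mid x,i_1,\ldots,i_{k-1})\ge n\,\mu(U).
\]
As $\mu$ has full support, $\mu(U)>0$. This contradicts Lemma \ref{lem:sublinear}.
\end{proof}

\begin{lemma}\label{lem:pisot}
The numbers $\beta$ and $\ga$ are algebraic integers, and neither lies in $\Z$. Furthermore, $|\si(\beta\ga)|<1$ for every embedding $\si:\KK\to\C$ other than the inclusion.
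\end{lemma}
\begin{proof}
We use Lemma \ref{lem:expanding} throughout. If $\beta$ were transcendental, an automorphism of $\C$ sending $\beta$ to $\beta+1$ would give an expanding embedding. The same holds for $\ga$, so $\KK$ is a number field. If $\beta$ or $\ga$ were not an algebraic integer, the completion at some prime would give an expanding embedding. Since the two bases are not both in $\Z$, we get $\KK\ne\Q$. So $\KK$ has a complex embedding other than the inclusion. It is not expanding, and therefore $\beta,\ga\notin\Z$.

Suppose the last assertion fails. Then $|\si\beta|=|\si\ga|=1$ for some $\si$. Complex conjugation preserves $\si(\KK)$, and it induces an involution $\tau$ of $\KK$ with $\tau\beta=1/\beta$ and $\tau\ga=1/\ga$. In particular every element of $G$ is an algebraic integer. If $\si_1:\KK\to\C$ is neither the inclusion nor $\tau$, then neither $\si_1$ nor $\si_1\circ\tau$ is the inclusion, and so $|\si_1\beta|=|\si_1\ga|=1$. Hence all conjugates of the elements of $G\cap[1,2]$ have modulus at most $2$. Only finitely many algebraic integers in $\KK$ have this property, whereas $G$ is dense. This is a contradiction.
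\end{proof}

The next lemma says that the two maps commute on a family of finite configurations of points.

\begin{lemma}\label{lem:config}
There are a finite set $F\ni0$ and an open interval $J$ with $J+F\subset(0,1)$, such that for every $y\in J$ the measure
\[
\sum_{f\in F}\de_{T_w(y+f)}
\]
depends on the word $w$ only through its slope.
\end{lemma}
\begin{proof}
As $h(\mu,T_\beta)=0$, the first digit of $x$ is almost surely a function of $T_\beta x$. So $T_\beta$ is invertible modulo $\mu$-null sets, and the same is true of $T_\ga$. Hence there is a Borel set $X$ of full measure which each of the two maps sends bijectively onto itself.

Let $R=\Z[\beta^{\pm1},\ga^{\pm1}]$, and for $x\in X$ put $[x]=X\cap(x+R)$. By (\ref{eq:affine}), $x'-x\in R$ if and only if $T_wx'-T_wx\in R$. So $T_w$ maps $[x]$ bijectively onto $[T_wx]$. Again by (\ref{eq:affine}), the class $[T_wx]$ depends only on $x$ and $S_w$.

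Let $P=T_\ga\circ T_\beta$ and $\La=\beta\ga$. For $x'\in[x]$ we have
\[
P^nx'-P^nx=\La^n(x'-x)-\sum_{l=1}^ne_l\La^{n-l},
\]
where the $e_l$ lie in a fixed finite subset of $\Z[\beta,\ga]$. For large $n$ this number belongs to $\Z[\beta,\ga]$. It has modulus less than $1$. By Lemma \ref{lem:pisot}, for large $n$ its images under the other embeddings are bounded by a constant independent of $x$ and $x'$. So there is a finite set $D$ such that $P^nx'-P^nx\in D$ for all large $n$.

Since $P$ is injective on $X$, every class has at most $\#D$ elements. It follows that for each $x\in X$ and all large $n$, the point $P^nx$ lies in the Borel set
\[
X_1:=\set{y\in X: [y]\subset y+D}.
\]
As $P$ preserves $\mu$, we get $\mu(X_1)=1$, and so $X_1$ is dense. It is the union of the finitely many sets $\set{y\in X:[y]=y+F}$ with $0\in F\subset D$. One of these is therefore dense in an open interval $J$, and then $J+F\subset(0,1)$. The assertion holds for the points $y$ of that set by the second paragraph. It extends to all of $J$ because each $T_w$ is right-continuous.
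\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
By symmetry assume $\ga<\beta$. By Lemma \ref{lem:pisot} the number $\ga_0:=\ga-\lfloor\ga\rfloor$ lies in $(0,1)$. Take $F$ and $J$ from Lemma \ref{lem:config}, and let $\kappa_{a,b}(y)$ be the measure in that lemma for the slope $\beta^a\ga^b$. Let $\kappa_{a,b}(y-)$ be its limit from the left, which is a measure on $[0,1]$. Put
\[
Z_{a,b}:=\set{y\in J:\ \kappa_{a,b}(y)\text{ has an atom at }0}.
\]
Both maps fix $0$, so these sets increase with $a$ and with $b$. We claim that
\begin{equation}\label{eq:Z}
Z_{a+1,b}\subset Z_{a,b+1}\quad\text{for all }a,b\ge0.
\end{equation}

Suppose $y\in Z_{a+1,b}\setminus Z_{a,b+1}$. Then $y\notin Z_{a,b}$. Fix a word $w$ of slope $\beta^a\ga^b$. For each $f\in F$ we follow the pair (left limit, value) of the function $T_w(\cdot+f)$ at $y$. Since $y\notin Z_{a,b}$, every pair has the form $(z,z)$ with $z\in(0,1)$. Applying either map turns a pair of this form into another pair of this form, or into $(1,0)$. Applying $T_\ga$ turns $(1,0)$ into $(\ga_0,0)$.

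First apply $T_\ga$ and then $T_\beta$. As $y\notin Z_{a,b+1}$, no pair $(1,0)$ appears at the first step. So the measures $\kappa_{a+1,b+1}(y-)$ and $\kappa_{a+1,b+1}(y)$ give the same mass to $(0,1)$.

Now apply $T_\beta$ and then $T_\ga$. As $y\in Z_{a+1,b}$, a pair $(1,0)$ does appear at the first step, and it becomes $(\ga_0,0)$. So $\kappa_{a+1,b+1}(y-)$ gives strictly more mass to $(0,1)$ than $\kappa_{a+1,b+1}(y)$ does. This contradiction proves (\ref{eq:Z}).

By (\ref{eq:Z}) we have $Z_{n,0}\subset Z_{0,n}$ for all $n$. Since $0\in F$, the set $Z_{n,0}$ contains all zeros of $T_\beta^n$ in $J$, and there are at least $|J|\beta^n-1$ of these. By Lemma \ref{lem:count}, applied to $\ga$, the map $T_\ga^n$ has at most $(n+1)(\ga^n+1)$ zeros. Therefore
\[
|J|\beta^n-1\le\#F\cdot(n+1)(\ga^n+1)\quad\text{for all }n,
\]
which is impossible because $\ga<\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:1}]
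Let $\mu$ be a non-atomic bi-invariant probability measure. By Lemma \ref{lem:dim} its restriction to $\set{\al_\mu=0}$ is bi-invariant, so this set is null by Proposition \ref{prop:zero}. Lemma \ref{lem:01} then gives $\al_\mu=1$ almost everywhere. Applying Lemma \ref{lem:dim} to each of the two maps, we conclude that $\mu=\nu_\beta=\nu_\ga$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
Let $X$ be a finite bi-invariant set. Each of its points is eventually periodic under both maps, so $X\subset\Q(\beta)\cap\Q(\ga)$ by (\ref{eq:affine}). If $X$ contained some $x\ne0$, then $\beta=(T_\beta x+\lfloor\beta x\rfloor)/x$ would lie in $\Q(\ga)$, and likewise $\ga\in\Q(\beta)$. So $X\subset\set0$. Hence the orbit of every $x\ne0$ is infinite, and it is dense by Theorem \ref{main:2}.

Let $\mu$ be a bi-invariant probability measure. Its atomic and non-atomic parts are both bi-invariant. For each $c>0$ the atoms of mass at least $c$ form a finite bi-invariant set, so the atomic part is a multiple of $\de_0$.

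The two bases are not both integers. So if the non-atomic part is non-zero, then $\nu_\beta=\nu_\ga$ by Theorem \ref{main:1}. By (\ref{eq:parry}) the jumps of the density of $\nu_\ga$ occur at points of $\Z[\ga]$, while the density of $\nu_\beta$ jumps at $\beta-\lfloor\beta\rfloor$ unless $\beta\in\Z$. In either case $\beta\in\Q(\ga)$. By symmetry the two fields are equal, contrary to the hypothesis.
\end{proof}

\section{Final remarks}\label{s5}

Theorem \ref{main:2} shows that the Devil's staircase of \cite{KKLL} collapses when a second, independent base is added. The function $t\mapsto\dim_HK_{\beta,\ga}(t)$ equals $1$ at $t=0$ and vanishes for all $t>0$. So its bifurcation set, in the sense of \cite{BK}, is $\set0$. The set $K_{\beta,\ga}(t)$ itself changes only finitely often on each interval $[t_0,1)$ with $t_0>0$.

Our method does not settle Furstenberg's original conjecture. Section \ref{s3} and Lemmas \ref{lem:pairing}--\ref{lem:sublinear} apply to integer bases as well. But then the two maps commute, so the entropy in Lemma \ref{lem:sublinear} is zero and no contradiction can come from it. There is also no expanding embedding, and the argument for (\ref{eq:Z}) needs a non-integer base.

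Because the maps do not commute, there may be stationary measures even when there is no non-atomic bi-invariant measure. We used invariance under each individual word in Lemma \ref{lem:01} and throughout Section \ref{s4}. By analogy with \cite{BQ,BFLM}, we expect that stationarity is enough.

\begin{conjecture}
Let $\beta\nsim\ga$, not both integers. Then every non-atomic probability measure $\mu$ with $\mu=\frac12(T_\beta)_*\mu+\frac12(T_\ga)_*\mu$ is absolutely continuous.
\end{conjecture}

\end{document}
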